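# Centered rarefaction waves up to vacuum for 1 < γ < 3, and the two-rarefaction Riemann problem in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the full Euler equations in any dimension and every $1<\gamma<3$, we construct the centered rarefaction wave that joins arbitrary smooth data to vacuum across a curved interface. It is unique among bounded admissible solutions, and the statement is false for $\gamma>3$. We also solve the two-rarefaction Riemann problem, with or without cavitation, assuming no smallness, irrotationality or higher-order compatibility. For monatomic gases we obtain global solutions without symmetry.

## 1. Results

### 1.1 Setting

Let $d\ge2$, $p=\rho^\gamma e^S$ and $e=\frac12\rho|v|^2+\frac p{\gamma-1}$. An *admissible solution* is a bounded measurable triple $(\rho\ge0,v,S)$ satisfying, in the sense of distributions and with its initial data,
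$$\partial_t\rho+\operatorname{div}(\rho v)=0,\qquad \partial_t(\rho v)+\operatorname{div}(\rho v\otimes v)+\nabla p=0,$$
$$\partial_te+\operatorname{div}((e+p)v)\le0,\qquad \partial_t(\rho\min(S,k))+\operatorname{div}(\rho v\min(S,k))\ge0\quad(k\in\mathbb R).$$
For constant $S$ these are the usual entropy solutions of the isentropic system. Our solutions satisfy all four relations with equality.

Put
$$\beta=\frac{\gamma-1}2,\qquad\theta=\frac{\gamma-1}{\gamma+1},\qquad a=e^{S/2\gamma},\qquad q=\frac{\sqrt\gamma}\beta\,p^{\beta/\gamma}.$$
The sound speed is $c=\beta aq$. In the variables $U=(q,v,S)$ of [MUK], the equations read
$$\mathcal E(U):=\partial_tU+\sum_jA(U;e_j)\partial_jU=0,\qquad A(U;\nu)=(v\cdot\nu)I+\beta qK(S;\nu),$$
where $K(S;\nu)(w^q,w^v,w^S)=(\nu\cdot w^v,a^2w^q\nu,0)$. The matrix $\operatorname{diag}(a^2,I,1)$ symmetrizes this system for every $q$.

We write $C_b^\infty$ for functions that are bounded together with all their derivatives. The interface $\Gamma\subset\mathbb R^d$ is a compact smooth hypersurface or the graph of a $C_b^\infty$ function. *Smooth data* on one side of $\Gamma$ are $C_b^\infty$ up to $\Gamma$, with $\inf q>0$. Strict inequalities on $\Gamma$ are understood to hold uniformly.

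### 1.2 Previous results

Alinhac [A] constructed multidimensional rarefaction waves away from vacuum for compatible data. Chen and Li [CL, Li] studied compatibility to all orders and multi-wave patterns, also away from vacuum. Expansion into vacuum was studied in the analytic category by Bautin and Deryabin [BD]. The best results I know for the smooth problems considered here are the following.

- Luo and Yu [LY] proved structural stability and uniqueness of two rarefaction waves without vacuum, for irrotational flow.
- Jia and Luo [JL1] allowed vorticity. Their two-rarefaction result requires compatibility conditions on normal derivatives up to high order. They also treat patterns with a shock or a vortex sheet.
- Jia and Luo [JL2] proved structural stability of two rarefaction waves enclosing a vacuum for $\gamma\in(1,1.3]\cup\{7/5,5/3\}$, with $W^{2,\infty}$ bounds. They announce the range $(1,5/3]$.

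All three concern small perturbations of planar data with a flat interface, for isentropic flow in two dimensions.

### 1.3 New results

Let $\Omega$ be one side of $\Gamma$, with outer normal $n$, and let $U_0$ be smooth data on $\Omega$. Extend $U_0$ to $C_b^\infty(\mathbb R^d)$ and let $U^\flat$ be the resulting smooth local solution. Near $\Gamma$, let $\varphi$ solve $\varphi_t+v^\flat\cdot\nabla\varphi=c^\flat|\nabla\varphi|$, where $\varphi(0)$ is the signed distance to $\Gamma$, negative in $\Omega$. The rays
$$\partial_tX=v^\flat-c^\flat\nabla\varphi/|\nabla\varphi|,\qquad X(0,\sigma)=\sigma\in\Gamma,$$
sweep out the *leading front* $\{\varphi=0\}$. This front bounds a region $\Omega_t$ with $\Omega_0=\Omega$. On $\Gamma$ define
$$V=v_0+\frac{2c_0}{\gamma-1}n,\qquad U_*=(0,V,S_0),\qquad W_0=U_0-U_*=(q_0,-a_0q_0n,0),$$
and set
$$\Phi(t,y,\sigma)=(1-y)(\sigma+tV(\sigma))+yX(t,\sigma).$$

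**Theorem 1 (expansion into vacuum).** *Let $1<\gamma<3$. Take any smooth data on $\Omega$, with vacuum outside. There are $T>0$ and $W\in C_b^\infty([0,T]\times(-\infty,0]\times\Gamma)$, with $W|_{t=0}=W_0$, such that the following formulas define an admissible solution:*

- *$U=U^\flat$ in $\Omega_t$;*
- *$U(t,\Phi(t,y,\sigma))=U_*(\sigma)+yW(t,\log y,\sigma)$ in the fan $0<y\le1$, where $q>0$;*
- *$\rho=0$ elsewhere.*

*The solution is continuous across the leading front. It is the only admissible solution with these data.*

Uniqueness refers to $(\rho,\rho v,\rho S)$. The vacuum boundary is exactly $\{\sigma+tV(\sigma)\}$, and the fan has infinite regularity with respect to $\partial_t$, $y\partial_y$ and $\partial_\sigma$.

Now let $\Gamma$ separate $\Omega_-$ from $\Omega_+$, with $n$ pointing into $\Omega_+$, and take smooth data $U_\pm$ on $\Omega_\pm$. On $\Gamma$ put $V_\pm=v_\pm\mp\frac{2c_\pm}{\gamma-1}n$ and $[f]=f_+-f_-$.

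**Theorem 2 (Riemann problem).** *Let $1<\gamma<3$. In each of the following cases there is an admissible solution on some interval $[0,T]$.*

*(a) Suppose $[v]\cdot n>\frac2{\gamma-1}(c_++c_-)$ on $\Gamma$. The solution consists of the two solutions of Theorem 1, separated by vacuum. It is unique if $|[V]|<2[V]\cdot n$ and $|[S]|<2\gamma$ on $\Gamma$.*

*(b) Suppose that on $\Gamma$ we have $[S]=0$, $[v]$ is parallel to $n$, and*
$$\tfrac2{\gamma-1}|c_+-c_-|<[v]\cdot n<\tfrac2{\gamma-1}(c_++c_-).$$
*The solution is unique, has no vacuum, and is continuous for $t>0$. It consists of the two solutions of Theorem 1, cut off at smooth characteristic hypersurfaces $H_\pm$ inside the fans, and a middle region. A smooth material hypersurface issuing from $\Gamma$ divides the middle region into two parts. The solution is $C_b^\infty$ on the closure of each part.*

The hypotheses of (b) say only that the planar Riemann problem at each point of $\Gamma$ is solved by two rarefaction waves and nothing else. Derivatives may jump across the material hypersurface. This is why no further compatibility is needed.

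**Corollary 3 (structural stability).** *Let $\Gamma=\{x_1=0\}$, and let constant states $\bar U_\pm$ satisfy (a) or (b). For all $T^*<\infty$ and $k\in\mathbb N$ there are $N,\varepsilon_0,C$ with the following property. Suppose that $\varepsilon:=\max_\pm\|U_\pm-\bar U_\pm\|_{C^N}\le\varepsilon_0$ and, in case (b), that $[S]=0$ and $[v]\parallel n$. Then Theorem 2 holds with $T=T^*$. The profiles $W_\pm$ and the four boundaries of the fans differ from the planar ones by at most $C\varepsilon$ in $C^k$.*

Periodic data give periodic solutions, by uniqueness in Theorems 1 and 2(b). Thus the setting $\mathbb R\times\mathbb T$ of [LY, JL1, JL2] is included.

**Corollary 4 (global solutions).** *Let $\gamma=1+2/d$, let $\Omega$ be bounded, and take any smooth data $(q_0,v_0,S_0)$. For all large $\lambda$, the solution of Theorem 1 with data $(q_0,v_0+\lambda x,S_0)$ extends to all $t>0$. At all times it consists of a smooth core, a smooth fan and vacuum, with no shock.*

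**Proposition 5 (sharpness).** *For every $\gamma>3$, the conclusion of Theorem 1 fails for some planar isentropic data.*

The endpoint $\gamma=3$ is left open. We work with $C^\infty$ data and do not compute $N$. In particular, we do not claim the estimates without derivative loss of [LY, JL1].

**Method.** Opening the fan and solving to infinite order at $t=0$ goes back to [A]. We convert characteristic problems into Cauchy problems as Rendall [R] does; a related reduction is used in [JL1]. The main new observation is that, after subtracting $U_*$ and dividing by $y$, the vacuum boundary becomes a cylindrical end $\log y\to-\infty$ on which all coefficients are bounded. The formal solution is bounded on this end when $2\theta<1$, that is, when $\gamma<3$.

## 2. Tools

We decrease $T$ finitely many times without comment. Coefficients of systems are $C_b^\infty$, and symmetrizers are uniformly positive, for bounded values of the unknown. Derivatives in local coordinates on $\Gamma$ are written $\partial_i$. A $C_b^\infty$ function is *flat* if each of its derivatives is $O(t^k)$ for every $k$. Set
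$$\|w\|^2=\sup_{x_0}\int e^{-\langle x-x_0\rangle}|w|^2,\qquad\langle x\rangle=(1+|x|^2)^{1/2}.$$

We use three standard facts.

1. **Local existence** [K, M]. A symmetrizable quasilinear system with $C_b^\infty$ data has a $C_b^\infty$ solution, which continues while its $W^{1,\infty}$ norm stays bounded. By finite propagation speed, this also holds on $\Gamma$ and $\mathbb R\times\Gamma$.
2. **Energy inequality.** Let a bounded Lipschitz function $w$ solve a linear symmetrizable system with right side $O(|w|)$. Suppose the boundary matrix of the domain, taken with the outward conormal, has no negative eigenvalue. Then the exponentially weighted energy satisfies $E'\le CE$.
3. **Borel's lemma.** Any formal power series with $C_b^\infty$ coefficients is the Taylor series of a $C_b^\infty$ function. This function is a sum of cut-off terms that converges in $C_b^\infty$.

The next lemma is a standard Fuchsian argument.

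**Lemma 6.** *Let $\mathcal M$ be $\Gamma$ or $\mathbb R\times\Gamma$, and let $Z_j$ be finitely many $C_b^\infty$ vector fields that uniformly span its tangent spaces. Suppose that*
$$t\partial_tw+\sum_jA^j(t,x,w)Z_jw+F(t,x,w)=0$$
*is symmetrizable on $[0,T]\times\mathcal M$ and that $F(t,x,0)$ is flat. Then there is a flat solution on some $[0,T']\times\mathcal M$. For a linear system, $T'=T$.*

*Proof.* Solve with $w=0$ at $t=\delta>0$. Let $m\ge m_0=\dim\mathcal M+4$ and commute with $Z^\alpha$, $|\alpha|\le m$. Apart from a flat term, the errors are bounded multiples of products $\prod Z^{\alpha_i}w$ with $|\alpha_i|\le m$ and $\sum|\alpha_i|\le m+1$. By Sobolev's inequality, all factors but one are bounded in terms of $\sum_{|\alpha|<m}\|Z^\alpha w\|$.

Hence the symmetrized energy $E_m$ of order $m$, with weight $e^{-\langle x-x_0\rangle}$, satisfies
$$tE_m'\le C_mE_m+C_{m,k}t^k\quad\text{for all }k.$$
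Here $C_m$ depends on a bound for the preceding sum, but not on $k$, $\delta$ or $x_0$. For $k\ge C_m+1$ we get $E_m\le C_{m,k}t^k$.

For $m=m_0$, this closes the bootstrap $\sup_{x_0}E_{m_0}\le1$ up to a time $T'$ independent of $\delta$. Induction on $m$ gives all the other bounds on the same interval. A linear system needs no bootstrap.

Let $\delta\to0$ along a subsequence, using Arzelà–Ascoli. All spatial derivatives of the limit are $O(t^k)$ for every $k$. The equation gives the same for time derivatives. ∎

Next consider an operator
$$\mathcal N(W)=t\partial_tW+B\partial_sW+\sum_iC^i\partial_iW+F\tag{1}$$
whose coefficients depend on $(t,s,\sigma,W)$.

**Lemma 7.** *Let $W\in C_b^\infty$ with $\mathcal N(W)$ flat. Suppose that $b=B(W)|_{s=0}$ has $0$ as a uniformly isolated simple eigenvalue, with $C_b^\infty$ left and right null vectors $l,r$ satisfying $l\cdot r=1$. Suppose also that*
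$$l\cdot\mathcal N(W)=0\quad\text{on }s=0.\tag{2}$$
*Then we can add to $W$ a flat function, vanishing on $s=0$ and supported in any prescribed strip $|s|<\delta$, so that $\mathcal N(W)$ is flat and vanishes to infinite order on $s=0$.*

Since $lb=0$, condition (2) involves only the trace of $W$. It therefore holds whenever that trace is the trace of an exact solution.

*Proof.* Suppose inductively that $\mathcal N(W)=s^mR+O(s^{m+1})$, with $R(t,\sigma)$ flat and $l\cdot R=0$. This holds for $m=0$. Let $h$ be the flat solution of $(m+1)bh=-R$, $l\cdot h=0$. For any scalar $\alpha(t,\sigma)$,
$$\mathcal N\big(W+s^{m+1}(h+\alpha r)\big)=s^{m+1}R'+O(s^{m+2}),$$
where
$$l\cdot R'=t\partial_t\alpha+\sum_i(l\cdot C^ir)\partial_i\alpha+P(t,\sigma,\alpha).$$
The function $P(t,\sigma,0)$ is flat. Moreover, $P$ is at most quadratic in $\alpha$ when $m=0$, and affine when $m\ge1$.

Lemma 6 gives a flat $\alpha$ with $l\cdot R'=0$. The time interval shrinks only when $m=0$. Sum the corrections by Borel's lemma in $s$. The sum is flat, because flat functions form a closed subspace of $C_b^\infty$. ∎

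## 3. Existence in Theorem 1

**Step 1: the equation on the cylinder.** Write $X-\sigma-tV=tE(t,\sigma)$. Then $E\in C_b^\infty$ and
$$E(0,\sigma)=-\ell n,\qquad\ell=(1+\beta)a_0q_0=c_0/\theta.$$
For small $t$, the formula $x=\sigma+tV+zE$ therefore defines smooth coordinates $(z,\sigma)$ on a fixed neighbourhood of $\Gamma$. We have $z=ty$, and $\nabla z=-n/\ell$ at $t=z=0$.

Put $s=\log y\le\frac12$ and $U=U_*+yW$. Since $\partial_t\Phi=V+y\,\partial_t(tE)$, we have
$$A(U;\nu)-(\partial_t\Phi\cdot\nu)I=y\,\mathcal A(\nu),$$
where
$$\mathcal A(\nu)=\big((W^v-\partial_t(tE))\cdot\nu\big)I+\beta W^qK(S_0+yW^S;\nu).$$
The chain rule gives $(t/y)\mathcal E(U)=\mathcal N(W)$, with
$$\mathcal N(W)=t\partial_tW+\mathcal A(\nabla z)(\partial_sW+W)+t\sum_i\mathcal A(\nabla\sigma^i)(\partial_iU_*+e^s\partial_iW).$$
This is a symmetrizable operator of the form (1). Its coefficients are smooth functions of $(t,e^s,\sigma,W)$, so they are $C_b^\infty$ on the whole half-line $s\le\frac12$.

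Continuity across the leading front means
$$W|_{s=0}=G:=U^\flat(t,X)-U_*.$$
On this front $\nabla z$ is a negative multiple of $\nabla\varphi$. Hence $b=\mathcal A(\nabla z)|_{s=0,\,W=G}$ has eigenvalues
$$0\ \text{(simple)},\qquad-c^\flat|\nabla z|,\qquad-2c^\flat|\nabla z|.\tag{3}$$
Because $U^\flat$ is a solution, (2) holds for every $W$ with trace $G$.

**Step 2: a bounded formal solution.** Decompose vectors as
$$w^{(0)}=a_0w^q-w^v\cdot n,\qquad w^{(1)}=(w^v_{\rm tan},w^S),\qquad w^{(2)}=a_0w^q+w^v\cdot n.\tag{4}$$
The matrix $K(S_0;n)$ acts on $w^{(j)}$ as multiplication by $(j-1)a_0$. The vector $W_0$ has only a $(0)$ component. At $t=0$,
$$\mathcal A(\nabla z)=-\ell^{-1}\big[(W^v\cdot n+\ell)I+\beta W^qK(S_0+e^sW^S;n)\big].$$
For $W=W_0$ this acts on $w^{(j)}$ as multiplication by $-j\theta$. Thus $\mathcal N(W_0)=O(t)$.

Let $L$ be the linearization of $\mathcal A(\nabla z)(\partial_sW+W)$ at $t=0$, $W=W_0$. With $\kappa_0=\theta a_0q_0/\gamma$, differentiation gives
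$$\begin{aligned}
(Lw)^{(1)}&=-\theta(\partial_s+1)w^{(1)},\\
(Lw)^{(2)}&=-2\theta(\partial_s+1)w^{(2)}-\kappa_0e^sw^S,\\
(Lw)^{(0)}&=w^{(0)}-(1-2\theta)w^{(2)}+\kappa_0e^sw^S.
\end{aligned}$$

A series $\sum t^kW_k(s,\sigma)$ solves $\mathcal N=0$ formally if $(k+L)W_k=F_k$ for every $k\ge1$. Here $F_k$ is determined by $W_0,\dots,W_{k-1}$, and it is $C_b^\infty$ if they are.

We solve first for the component $j=1$ and then for $j=2$, prescribing at $s=0$ the corresponding Taylor coefficient of $G$. Each equation has the form $(k-j\theta)w-j\theta\partial_sw=f$. Its solution is
$$w(s)=e^{\mu s}w(0)+\frac1{j\theta}\int_s^0e^{\mu(s-s')}f(s')\,ds',\qquad\mu=\frac k{j\theta}-1.$$
**Since $\gamma<3$, we have $\mu\ge\frac1{2\theta}-1>0$.** So $w$ is $C_b^\infty$ on $s\le\frac12$. The equation for the $(0)$ component is algebraic, with coefficient $k+1$.

Borel's lemma now gives $W^a\in C_b^\infty$ with $\mathcal N(W^a)$ flat.

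**Step 3: matching on the front.** Suppose that $D=W^a|_{s=0}-G$ is not flat. By Step 2 its first nonzero Taylor term is $t^k\alpha(\sigma)W_0$, with $k\ge1$. Since $LW_0=W_0$,
$$\mathcal N(W^a-D)=-(k+1)t^k\alpha W_0+O(t^{k+1}).$$
But $W^a-D$ has trace $G$ and so satisfies (2), while $l\cdot W_0\ne0$ at $t=0$. Hence $\alpha=0$, a contradiction.

So $D$ is flat. Subtract it and apply Lemma 7. We may now assume that $W^a|_{s=0}=G$, and that $\mathcal N(W^a)$ is flat and vanishes to infinite order on $s=0$.

**Step 4: the exact solution.** The function $f=\mathbf 1_{s\le0}\mathcal N(W^a)$ is smooth and flat on $[0,T]\times\mathbb R\times\Gamma$. Consider
$$\mathcal N(W^a+w)-\mathcal N(W^a)+f=0.$$
Extend the operator $w\mapsto\mathcal N(W^a+w)-\mathcal N(W^a)$ to all $s\in\mathbb R$ by replacing $s$ in its coefficients with $\chi(s)$. Here $\chi\le\frac12$ is smooth, equals $s$ for $s\le\frac14$, and is constant for large $s$. Lemma 6 gives a flat solution $w$.

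On $s\ge0$ we have $f=0$. There $w$ solves the linear system whose principal coefficients are frozen at $w=0$, with right side $O(|w|)$. The outward boundary matrix is $-b$, which has no negative eigenvalue by (3). The energy inequality, in the time $\log t$, gives $tE'\le CE$. Since $w$ is flat, it follows that $w=0$ on $s\ge0$.

Thus $W=W^a+w$ solves $\mathcal N(W)=0$ on $s\le0$, with trace $G$. Also $W^q=q_0+O(t)>0$.

The resulting flow is bounded and piecewise classical. For $t>0$ its conserved quantities and fluxes are continuous, including at the vacuum boundary. It converges almost everywhere to the data as $t\to0$. It is therefore admissible. ∎

Since $\partial_yU=W+\partial_sW=W_0+O(t)$, we also have, uniformly in the fan,
$$\nabla v=\omega\,n\otimes n+O(1),\qquad\nabla c=-\beta\omega\,n+O(1),\qquad S=S_0(\sigma)+O(t),\qquad\omega=\frac1{(1+\beta)t}.\tag{5}$$

## 4. Jumps of derivatives across a material surface

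The middle region in Theorem 2(b) requires an existence result for gradient waves; compare [ST]. We prove the version we need.

For a map $\eta(t,\xi)$, let $\nabla^\eta=(\nabla_\xi\eta)^{-T}\nabla_\xi$ and $J=\det\nabla_\xi\eta$. The Lagrangian equations with a source $f(t,\xi)$ are
$$\partial_t\eta=v,\qquad\mathcal P(\eta,U):=\partial_tU+\beta q\sum_jK(S;e_j)\partial_j^\eta U=f,\qquad\eta(0)=\mathrm{id}.\tag{6}$$

**Lemma 8.** *Let $U^\pm,g^\pm\in C_b^\infty([0,T]\times\mathbb R^d)$, with $\inf q^\pm>0$ and $\mathcal E(U^\pm)-g^\pm$ flat. Let $\eta^\pm$ be the flows of $v^\pm$. Suppose that $U^+=U^-$ and $g^\pm=0$ on $\eta^-(t,\Gamma)$ for all $t$. Put $f^\pm=g^\pm\circ\eta^\pm$, and $f=f^\pm$ for $\xi\in\Omega_\pm$.*

*Then for a short time (6) has a Lipschitz solution with $U(0)=U^\pm(0)$ on $\Omega_\pm$. It satisfies $|\nabla\eta-I|\le\frac12$ and $\inf q>0$, and $(\eta-\mathrm{id},U)$ is $C_b^\infty$ on each $[0,T]\times\overline{\Omega_\pm}$.*

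*Proof.* Let $r$ be the signed distance to $\Gamma$, positive in $\Omega_+$. Use normal coordinates $(r,\sigma)$ on $|r|<3r_0$. Let $Z$ range over $\partial_t$ and finitely many time-independent $C_b^\infty$ vector fields that

- are tangent to the level sets of $r$ on $|r|\le r_0$;
- uniformly span at least the tangent spaces of those level sets on $|r|\le2r_0$;
- uniformly span $\mathbb R^d$ on $|r|\ge2r_0$.

**Step 1: regularization.** The pairs $Y^\pm=(\eta^\pm,U^\pm\circ\eta^\pm)$ agree for $\xi\in\Gamma$. So $Y^+-Y^-=r\Delta$ near $\Gamma$, with $\Delta$ smooth. Take a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[1,\infty)$. For $\epsilon<r_0$ put
$$Y^\epsilon=Y^-+\chi(r/\epsilon)(Y^+-Y^-).$$
Near $\Gamma$ this equals $Y^-+\kappa\Delta$, where $\kappa=r\chi(r/\epsilon)$. Its Jacobian satisfies $J^\epsilon=1+O(t)$ uniformly in $\epsilon$.

Both $J$ and $J\partial_j^\eta U$ are Jacobian determinants. Hence $J\mathcal P$ is linear in $(\partial_r\eta,\partial_rU)$. It follows that $J^\epsilon\mathcal P(Y^\epsilon)$ is a smooth function of $(t,\xi,\kappa,\kappa')$, affine in $\kappa'$. Comparing with its values at $(\kappa,\kappa')=(0,0)$ and $(r,1)$ gives
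$$J^\epsilon\mathcal P(Y^\epsilon)=(1-\kappa')J^-\mathcal P(Y^-)+\kappa'J^+\mathcal P(Y^+)+\varrho.$$
The remainder $\varrho$ vanishes for $|r|\ge\epsilon$. For $|r|\le\epsilon$ it has the form $rF(t,\xi,r/\epsilon)$, with $F\in C_b^\infty$ independent of $\epsilon$. Define
$$f_\epsilon=\big((1-\kappa')J^-f^-+\kappa'J^+f^++\varrho\big)/J^\epsilon.$$
Then $f_\epsilon=f$ for $|r|\ge\epsilon$. Since $f^\pm=0$ on $\Gamma$, the function $f_\epsilon$ also has the form $rF(t,\xi,r/\epsilon)$ for $|r|\le\epsilon$. Consequently, every $Z^\alpha f_\epsilon$ and $Z^\alpha\nabla f_\epsilon$ is bounded uniformly in $\epsilon$. So is every $Z^\alpha\nabla Y^\epsilon$.

Solve (6) with source $f_\epsilon$ and data $Y^\epsilon(0)$. A smooth local solution exists, because in Eulerian variables, with $\Lambda=\eta^{-1}$, the problem is the symmetrizable system
$$\mathcal E(U)=f_\epsilon(t,\Lambda),\qquad(\partial_t+v\cdot\nabla)\Lambda=0\tag{7}$$
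for $(U,\Lambda-x)$. Since $\mathcal P(Y^\epsilon)-f_\epsilon$ is flat, the solution has the same Taylor series at $t=0$ as $Y^\epsilon$.

We now estimate this solution uniformly in $\epsilon$, as long as $|\nabla\eta-I|\le\frac12$ and $q\ge\frac12\inf q(0)$. We write $f$ for $f_\epsilon$.

**Step 2: normal derivatives.** System (6) says
$$\nabla^\eta q=\frac{f^v-\partial_tv}{\beta a^2q},\qquad\operatorname{div}^\eta v=\frac{f^q-\partial_tq}{\beta q},\qquad\partial_tS=f^S.\tag{8}$$
On $|r|\le2r_0$ put
$$\varpi_i=\partial_rv\cdot\partial_i\eta-\partial_iv\cdot\partial_r\eta,\qquad\Xi=(\partial_r\eta,\varpi,\partial_rS).$$
We claim that, for smooth functions $F_1$ and $F_2$,
$$\partial_rU=F_1(\xi,\Xi,U,ZU,Z\eta,f),\qquad\partial_t\Xi=F_2(\xi,\Xi,U,ZU,Z\eta,f,\nabla f).\tag{9}$$

First, $\partial_rq=\partial_r\eta\cdot\nabla^\eta q$ is given by (8). The definition of $\varpi$ gives each $\partial_rv\cdot\partial_i\eta$. The divergence equation gives $\partial_rv\cdot\nabla^\eta r$, and $\nabla^\eta r$ is orthogonal to all $\partial_i\eta$. This proves the first identity.

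The second follows from $\partial_t\partial_r\eta=\partial_rv$, $\partial_t\partial_rS=\partial_rf^S$ and
$$\partial_t\varpi_i=\partial_rf^v\cdot\partial_i\eta-\partial_if^v\cdot\partial_r\eta-\partial_r(\beta a^2q)\,\partial_iq+\partial_i(\beta a^2q)\,\partial_rq.$$

**Step 3: tangential estimates.** For $m\ge2d+10$ and $k=\lfloor m/2\rfloor+2$, put
$$N_m=\sum_{|\alpha|\le m}\|Z^\alpha(\eta-\mathrm{id},U)\|+\sum_{|\alpha|<m}\|Z^\alpha\Xi\|,$$
$$M_m=\sum_{|\alpha|\le k}\|Z^\alpha(\eta-\mathrm{id},U)\|_\infty+\sum_{|\alpha|<k}\|Z^\alpha\Xi\|_\infty.$$
The norms of $\Xi$ are taken over $|r|\le2r_0$. Both quantities are initially bounded uniformly in $\epsilon$. Write $\mathcal B$ for any bound of the form $C(M_m)(1+N_m)$.

In each product arising below from Leibniz' rule, all factors but one are controlled in $L^\infty$ by $M_m$. Thus (9) gives
$$\|Z^\alpha\nabla(\eta,U)\|_\infty\le C(M_m)\quad(|\alpha|<k),\qquad\|Z^\alpha\nabla(\eta,U)\|\le\mathcal B\quad(|\alpha|<m).$$
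The Sobolev inequality $\|h\|_\infty\le C\sum_{|\alpha|\le d}(\|Z^\alpha h\|+\|Z^\alpha\nabla h\|)$ then gives
$$\|Z^\alpha(\eta-\mathrm{id},U)\|_\infty\le\mathcal B\qquad(|\alpha|\le m-1-d).\tag{10}$$
By (9), (10), $\partial_t\eta=v$ and $\partial_tS=f^S$, every term of $M_m$ and $N_m$ grows at a rate at most $\mathcal B$, except possibly $\|Z^\alpha(q,v)\|$ with $|\alpha|=m$.

For these terms use Alinhac's good unknown $\dot h=Z^\alpha h-Z^\alpha\eta\cdot\nabla^\eta h$. Differentiating $(\nabla\eta)^{-1}$ gives, for $h=q$ or $v$,
$$Z^\alpha\partial_j^\eta h=\partial_j^\eta Z^\alpha h-(\partial_j^\eta Z^\alpha\eta)\cdot\nabla^\eta h+R
=\partial_j^\eta\dot h+Z^\alpha\eta\cdot\nabla^\eta\partial_j^\eta h+R.$$
The remainder involves only $Z^{\alpha'}\nabla(\eta,h)$ with $|\alpha'|<m$, so $\|R\|\le\mathcal B$.

Apply $Z^\alpha$ to (8). The second derivatives multiplying $Z^\alpha\eta$ occur only in the combinations $\nabla^\eta(\nabla^\eta q)$ and $\nabla^\eta(\operatorname{div}^\eta v)$. By (8) itself, these are bounded by $C(M_m)$. Also $\|\partial_t(Z^\alpha\eta\cdot\nabla^\eta h)\|\le\mathcal B$. Hence
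$$\frac{\partial_t\dot v}{\beta a^2q}+\nabla^\eta\dot q=R_1,\qquad\frac{\partial_t\dot q}{\beta q}+\operatorname{div}^\eta\dot v=R_2,\qquad\|R_1\|+\|R_2\|\le\mathcal B.$$
Multiply by $Je^{-\langle\xi-\xi_0\rangle}(\dot v,\dot q)$ and integrate. The spatial terms combine into the weight times $J\operatorname{div}^\eta(\dot q\dot v)$, which we integrate by parts. We obtain
$$M_m(t)\le C+\int_0^t\mathcal B,\qquad N_m(t)\le C(M_m(t))\Big(1+\int_0^t\mathcal B\Big).\tag{11}$$

For $m=2d+10$, a continuity argument bounds $M_m$ and $N_m$ on an interval independent of $\epsilon$. The conditions on $\nabla\eta$ and $q$ persist there, and the smooth solution continues throughout it.

For larger $m$, suppose $M_{m-1}$ and $N_{m-1}$ are bounded. Then (10), at level $m-1$, bounds the first sum in $M_m$. The differentiated equation for $\Xi$ in (9) is linear in its top-order derivatives, so it bounds the second sum. Now (11) is linear in $N_m$. Thus all these norms are bounded on the same interval.

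**Step 4: the limit.** On $|r|\ge\epsilon$, all derivatives of the source and of the data are uniformly bounded. We show by induction on $j$ that all $Z^\alpha\partial_r^j\Xi$ and $Z^\alpha\partial_r^{j+1}(\eta,U)$ are uniformly bounded on $\epsilon\le|r|\le2r_0$.

The case $j=0$ is Step 3. For $j\ge1$, (9) shows that $\partial_r^j\Xi$ solves a linear ODE in $t$. By the induction hypothesis, its coefficients and source are bounded together with all their $Z$ derivatives. This bounds $Z^\alpha\partial_r^j\Xi$, and the first identity of (9) then bounds $Z^\alpha\partial_r^{j+1}U$.

Let $\epsilon\to0$ along a subsequence. The limit is Lipschitz, is $C_b^\infty$ on each side of $\Gamma$, and solves (6). ∎

## 5. Existence in Theorem 2

Apply Theorem 1 to each side.

In case (a) we have $[V]\cdot n>0$. Hence $x=\sigma+tV_-+\zeta[V]$ defines coordinates $(\zeta,\sigma)$ near $\Gamma$. The two gases occupy $\zeta<0$ and $\zeta>t$, so together they form an admissible solution.

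We turn to case (b).

**Step 1: the trailing fronts.** On $\Gamma$, let $a$ be the common value of $a_\pm$ and put
$$q_m=\tfrac12\big(q_++q_--[v]\cdot n/a\big).$$
The hypotheses give $0<q_m<\min(q_-,q_+)$. At $t=0$, the two fans take the same value $U_m(\sigma)$ at $y=q_m/q_\pm$.

In either fan, a hypersurface $y=h(t,\sigma)$ is characteristic for the family of that fan if
$$t\partial_th=(v-\partial_t\Phi)\cdot\nu+c|\nu|,\qquad\nu=\nabla z-t\sum_i\partial_ih\,\nabla\sigma^i.$$
At $t=0$ the right side vanishes for all values of $h$ and $\partial_ih$. Dividing by $t$ therefore gives a regular Hamilton–Jacobi equation. Solve it by characteristics with $h(0)=q_m/q_\pm$.

This gives hypersurfaces $H_\pm$ with $C_b^\infty$ traces $G_\pm(t,\sigma)$ of the fan solutions, parametrized by
$$X_\pm(t,\sigma)=\sigma+t(v_m\pm c_mn)+O(t^2).$$

From now on define $z$ and $s$ by $x=X_-+z(X_+-X_-)/t$ and $s=z/t$. Then $(t,z,\sigma)$ are smooth coordinates up to $t=0$, and the middle region is the wedge $0\le z\le t$. In these coordinates,
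$$\mathcal E(U)=\partial_tU+\hat A\partial_zU+\sum_i\hat C^i\partial_iU.$$
At $t=z=0$ and $U=U_m$, the matrix $\hat A$ acts on the component $(j)$ of (4) as multiplication by $j/2$.

**Step 2: a formal solution.** We seek two formal solutions $U^\pm=U_m+\sum_{k\ge1}U_k^\pm$, where $U_k^\pm$ is a homogeneous polynomial of degree $k$ in $(t,z)$. Let $z=\psi(t,\sigma)=t/2+O(t^2)$ be the formal material surface of $v^-$ issuing from $\Gamma$. Its coefficient of $t^k$ depends only on the $U_j^-$ with $j<k$.

The equations prescribe $(\partial_t+\frac j2\partial_z)U_k^{\pm(j)}$ in terms of lower orders. They determine $U_k^{\pm(j)}$ up to a $\sigma$-dependent multiple of $(z-jt/2)^k$. We fix these multiples by requiring that

- the components $(1),(2)$ of $U^--G_-$ vanish on $z=0$;
- the components $(0),(1)$ of $U^+-G_+$ vanish on $z=t$;
- the components $(0),(2)$ of $U^+-U^-$ vanish on $z=\psi$.

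This is possible because, in each case, $z-jt/2$ has a nonzero linear term on the surface concerned.

The remaining component on each surface matches automatically. Denote the difference in question by $U-U'$. The surface is characteristic for $U'$. Let $l$ be a left null vector of the corresponding boundary matrix. The relation $l\cdot\mathcal E(U')=0$ involves only the trace of $U'$.

Suppose that $U-U'=t^kw+O(t^{k+1})$ on the surface. Subtracting that relation from $l\cdot\mathcal E(U)=0$ gives $kt^{k-1}l\cdot w=O(t^k)$. So $l\cdot w=0$ at $t=0$. These functionals are exactly the missing components: $(0)$ on $z=0$, $(2)$ on $z=t$, and $(1)$ on $z=\psi$. Hence $w=0$.

**Step 3: an approximate solution.** Take Borel sums $U^\pm$, and extend them to $C_b^\infty([0,T]\times\mathbb R^d)$ with $\inf q^\pm>0$. Let $\mathcal C$ be the material surface of $v^-$ issuing from $\Gamma$.

A flat function of $(t,s,\sigma)$ with bounded support in $s$ is also smooth and flat in $(t,x)$. Add such functions to $U^-$ near $s=0$, and to $U^+$ near $s=\frac12$ and $s=1$, so that
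$$U^\pm=G_\pm\ \text{on }H_\pm,\qquad U^+=U^-\ \text{on }\mathcal C.$$

In the variables $(t,s,\sigma)$, the operator $t\mathcal E$ has the form (1), with $B=\hat A-sI$. Condition (2) holds on $H_\pm$ because the fans are exact solutions. By Lemma 7 we may assume that $\mathcal E(U^\pm)$ vanishes to infinite order on $H_\pm$.

Take $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near $[0,1]$, and set
$$g^-=(1-\chi(s)\mathbf 1_{s\ge0})\,\mathcal E(U^-),\qquad g^+=(1-\chi(s)\mathbf 1_{s\le1})\,\mathcal E(U^+).$$
These functions are $C_b^\infty$ and vanish in the wedge, and $\mathcal E(U^\pm)-g^\pm$ is flat.

**Step 4: the exact solution.** Lemma 8 gives a Lipschitz solution $(U,\Lambda)$ of (7), with the Lipschitz source $f$ in place of $f_\epsilon$.

Let $O_\pm$ be the part of the exterior of the wedge bounded by $H_\pm$. On $O_\pm$, the pair $(U^\pm,(\eta^\pm)^{-1})$ solves the same system with the same data. Its outward boundary matrix on $H_\pm$ has one zero eigenvalue, and all its other eigenvalues are positive. Freeze the principal coefficients at this pair and apply the energy inequality to the difference. This gives
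$$(U,\Lambda)=(U^\pm,(\eta^\pm)^{-1})\quad\text{on }O_\pm.$$

At each time, the maps $(\eta^\pm)^{-1}$ on the two sides of $\mathcal C$ combine into a bijection of $\mathbb R^d$. It agrees with the bijection $\Lambda$ outside the wedge. The two maps therefore send the wedge to the same set of labels, and $f=0$ on that set.

Thus $\mathcal E(U)=0$ in the wedge and $U=G_\pm$ on $H_\pm$. The solution is smooth on each side of $\eta(t,\Gamma)$. Gluing it to the two truncated fans completes the construction. ∎

## 6. Uniqueness

We use the relative entropy method of Dafermos and DiPerna, applied to rarefaction waves in [CC, FKV, LY]. Bars denote the constructed solution. Let $(\rho,v,S)$ be any admissible solution with the same data.

**Extension into vacuum.** In vacuum put $\bar c=\bar p=\bar S=0$, and extend $\bar v$ as follows.

- In Theorem 1, extend $V$ to $C_b^\infty(\mathbb R^d)$ and set $\bar v(t,x+tV(x))=V(x)$ for $x\notin\Omega$. This extension has bounded gradient.
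- In Theorem 2(a), set $\bar v=V_-+(\zeta/t)[V]$ in the gap $0\le\zeta\le t$.

In both cases $\bar v$ is locally Lipschitz for $t>0$, and $\bar D\bar v=0$ in vacuum, where $\bar D=\partial_t+\bar v\cdot\nabla$. Put $\vartheta=\bar c^2/(\gamma(\gamma-1))$. Almost everywhere, including in vacuum,
$$\bar D\bar v=-\gamma\nabla\vartheta+\vartheta\nabla\bar S,\quad\bar D\vartheta=-(\gamma-1)\vartheta\operatorname{div}\bar v,\quad\vartheta\bar D\bar S=0,\quad\bar D\bar p=-\gamma\bar p\operatorname{div}\bar v.\tag{12}$$

**The relative energy.** Put $u=v-\bar v$, $\delta=(S-\bar S)/\gamma$, and
$$\Pi=p+(\gamma-1)\bar p-\rho\bar c^2(1+\delta),\qquad\mathcal R=\tfrac12\rho|u|^2+\frac\Pi{\gamma-1}.$$
Equivalently,
$$\mathcal R=e-\rho v\cdot\bar v+\rho\big(\tfrac12|\bar v|^2-\gamma\vartheta+\vartheta\bar S\big)-\vartheta\rho S+\bar p.$$
Combine the four admissibility relations with these locally Lipschitz multipliers, taking $k>\sup S$. Using (12), we get
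$$\partial_t\mathcal R+\operatorname{div}\big(\mathcal Rv+(p-\bar p)u\big)\le Q,\tag{13}$$
$$Q=-\rho\,u\cdot(u\cdot\nabla)\bar v-\Pi\operatorname{div}\bar v-\beta^{-1}\rho\bar c\,\delta\,u\cdot\nabla\bar c.$$

With $g(\delta)=e^\delta-1-\delta$, we have the identity
$$\Pi=\big[p+(\gamma-1)\bar p-\gamma p^{1/\gamma}\bar p^{1-1/\gamma}\big]+\rho\bar c^2g(\delta).$$
The bracket is homogeneous of degree one and vanishes only at $p=\bar p$, to exactly second order. It is therefore comparable to $(\sqrt p-\sqrt{\bar p})^2$. Since $\delta$ and $u$ are bounded and $p\le C\rho$, it follows that $\rho\bar c^2\delta^2\le C\mathcal R$ and
$$|p-\bar p||u|\le(\sqrt p-\sqrt{\bar p})^2|u|+2|\sqrt p-\sqrt{\bar p}|\sqrt p\,|u|\le C\mathcal R.$$

So the flux in (13) is $O(\mathcal R)$. Moreover, $Q\le C\mathcal R$ outside the fans and the gap, and $Q\le C\mathcal R/t$ inside them.

Let $I(t)=\int\mathcal Re^{-|x|}dx$. The weak formulation with equal initial data gives $\operatorname{ess\,lim}_{t\to0}I=0$. The fans and the gap have weighted volume $O(t)$, and $\mathcal R$ is bounded. Hence $I'\le CI+C$, and
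$$I(t)\le Ct.\tag{14}$$

**The singular terms.** The function $\rho(k-S)_+$ is a nonnegative subsolution of the continuity equation, whose velocity is bounded. It therefore vanishes in any backward cone of slope $\|v\|_\infty$ on whose base it vanishes. This is the minimum entropy principle of [T].

Together with (5) and the hypotheses on $[S]$, it gives $t_1>0$ such that $\delta\ge-2$ in the fans wherever $\rho>0$ and $t\le t_1$. The function $g(\delta)/\delta^2=\int_0^1(1-\tau)e^{\tau\delta}d\tau$ is increasing, and $g(-2)>1$. Thus $g(\delta)\ge\delta^2/4$ there. By (5), with $n$ the outer normal of the gas concerned, in the fans we have
$$Q\le-\omega\rho\big(u\cdot n-\tfrac12\bar c\delta\big)^2+C\mathcal R\le C\mathcal R.$$

In the gap we have $\bar c=0$ and $\nabla\bar v=[V]\otimes n/(t[V]\cdot n)+O(1)$. The least eigenvalue of the symmetric part of $[V]\otimes n$ is $\frac12([V]\cdot n-|[V]|)$, and its trace is positive. Hence
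$$Q\le\Big(\frac\alpha t+C\Big)\mathcal R,\qquad\alpha=\sup_\Gamma\frac{|[V]|}{[V]\cdot n}-1<1.$$
Take $\alpha=0$ when there is no gap.

For almost all $0<\tau<t\le t_1$, Gronwall's inequality and (14) give
$$I(t)\le C(t/\tau)^\alpha I(\tau)\le Ct^\alpha\tau^{1-\alpha}.$$
Letting $\tau\to0$ shows that $I=0$ up to $t_1$. The inequality $I'\le CI/t$ extends this to $T$.

Finally, $\mathcal R=0$ forces $p=\bar p$, and also $v=\bar v$ and $S=\bar S$ where $\bar p>0$. This completes the proofs of Theorems 1 and 2. ∎

## 7. The corollaries and sharpness

**Proof of Corollary 3.** The constructions are uniform over bounded subsets of $C_b^\infty$ on which the strict inequalities hold uniformly. Indeed, the constants depend only on these bounds, and the cut-offs in Borel's lemma can be chosen for the whole set. Section 3 and the construction of $H_\pm$ also allow a smooth parameter $\lambda\in\mathbb T$, treated as one more tangential variable.

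We first prove the assertion on some interval $[0,T_0]$. If this were impossible, there would be data $U^j$ with
$$0<\varepsilon_j:=\|U^j-\bar U\|_{C^j}\le j^{-2}$$
for which it fails with $T_0=1/j$, $N=j$ and $C=j^2$. Consider the families
$$\bar U+\frac{\sin\lambda}{j\varepsilon_j}(U^j-\bar U).$$
They are bounded in $C_b^\infty$ and satisfy the hypotheses uniformly for large $j$. Their solutions therefore exist on a common interval, and the $\lambda$ derivatives of the profiles and fronts are bounded in $C^k$ by some $C'$.

At $\lambda=0$ the solution is the planar one, by uniqueness in Theorem 1 and Theorem 2(b). At $\sin\lambda=j\varepsilon_j$ the data are $U^j$, and the deviation is at most $2C'j\varepsilon_j$. This is a contradiction for large $j$.

For general $T^*$, apply this result to the data $U_\pm(Lx)$ with $L=T^*/T_0$, and rescale $(t,x)$ by $L$. ∎

**Proof of Corollary 4.** We use the projective symmetry of a monatomic gas, as in Serre [S]. Let $(\rho,v,S)$ be the solution of Theorem 1 on $[0,T]$. With $R=1+\lambda t$, define
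$$\tilde\rho=R^{-d}\rho(t/R,x/R),\qquad\tilde v=\frac{v(t/R,x/R)+\lambda x}R,\qquad\tilde S=S(t/R,x/R).$$
A particle path $x(\tau)$ becomes $Rx(t/R)$, so mass and entropy are transported. The acceleration is multiplied by $R^{-3}$. The term $\nabla p/\rho$ is multiplied by $R^{-1-d(\gamma-1)}=R^{-3}$.

We therefore obtain a solution with the same structure and with data $(q_0,v_0+\lambda x,S_0)$. If $\lambda\ge1/T$, then $t/R<T$ for every $t\ge0$. ∎

**Proof of Proposition 5.** Write $x=x_1$. Take planar data on $\{x<0\}$, with $S_0=0$, scalar velocity $v_0$, and $\partial_x(v_0+q_0)(0)<0$.

Suppose the conclusion of Theorem 1 holds. The solution is planar by uniqueness. It is isentropic for small $T$: along particle paths $t\dot y=y(-\theta+O(t))$, so every particle in the fan has entered through the leading front. Also, $(q,v)$ is Lipschitz up to the vacuum on each strip $t\ge\tau>0$.

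Put $w_\pm=v\pm q$. Follow the characteristic of speed $v+c$ from a point $x_0<0$ close to $0$, and let a prime denote the derivative along it. Then $w_+'=0$ and $(\log q)'=-\beta\partial_xw_-$. In particular, the characteristic stays in the gas until time $T$.

The derivative $\partial_xw_+$ is continuous across the leading front, because $w_+$ is continuous there and $w_+'=0$ on both sides. Differentiating the equation for $w_+$ gives Lax's identity [La]:
$$\Big(\frac{q^\mu}{\partial_xw_+}\Big)'=\frac{1+\beta}2\,q^\mu,\qquad\mu=\frac{1-\beta}{2\beta}<0.$$
The quotient starts negative and cannot reach zero. Hence $\int_0^Tq^\mu\,dt\le C$, uniformly as $x_0\to0$.

On the other hand, the mass to the right of the characteristic is nonincreasing, so it is at most $C|x_0|$. On $[T/2,T]$, the Lipschitz bound and the relation $\rho=\text{const}\cdot q^{1/\beta}$ bound this mass below by a constant times $q^{1+1/\beta}$, where $q$ is evaluated on the characteristic. So $q\to0$ uniformly there as $x_0\to0$. Since $\mu<0$, this contradicts the integral bound. ∎
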